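\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\V{\mathbb{V}}
\def\W{\mathbb{W}}
\def\DD{\mathcal D}
\def\EE{\mathcal E}
\def\KK{\mathcal K}
\def\NN{\mathcal N}
\def\OO{\mathcal O}
\def\VV{\mathcal V}
\def\Mbar{\overline{M}}
\def\Hs{H^{\le 2}}

\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem*{Thm-nonumber}{Theorem}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\numberwithin{equation}{subsection}

\begin{document}

\title{Quantum cohomology of $[\C^N/G]$ and variations of Hodge structure}
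\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite subgroup $G\subset\SL(N,\C)$, we construct a family of
integral local systems on a punctured line whose twisted periods compute the
big equivariant quantum cohomology of $[\C^N/G]$. At the orbifold point the
local system underlies a polarized variation of Hodge structure. We prove that
this variation deforms precisely along the small quantum cohomology.

It follows that the small quantum cohomology continues to a global K\"ahler
moduli space, finite over a configuration space. The group need not be
abelian, and $\C^N/G$ need not have a crepant resolution.
\end{abstract}

\maketitle

\section{Introduction}

This paper proves a Hodge-theoretic mirror theorem for all Gorenstein quotient
stacks $[\C^N/G]$. For abelian $G$, the mirror is a family of hypersurfaces in
a torus, and the genus zero Gromov-Witten invariants are read off from its
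periods. For a general finite group no such family is known. We show that the
polarized integral variation of Hodge structure which it would carry exists
all the same, and that its periods give the invariants.

The construction begins with a lattice and a set of reflections, one for each
irreducible representation of $G$, as in the McKay correspondence for
surfaces. We place these reflections at variable points of $\C^*$. The
positions of the points turn out to be coordinates on the big quantum
cohomology, and Hodge theory singles out the small quantum cohomology among
them.

\subsection{The invariants of $[\C^N/G]$}\label{s:invariants}
Let $V=\C^N$, and let $G\subset\SL(V)$ be finite. We work equivariantly for
the scaling action on $V$ and set the equivariant parameter equal to $1$; it
can be restored by homogeneity. Adding a trivial summand to $V$ then leaves
the genus zero invariants unchanged, so \emph{we assume throughout that $N$ is
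even}.

Write the eigenvalues of $g\in G$ as $e^{2\pi i\theta_j(g)}$ with
$\theta_j(g)\in[0,1)$. The integer $\age(g)=\sum_j\theta_j(g)$ is positive for
$g\neq1$. Let $c(g)$ be the order of the centralizer of $g$. The Chen-Ruan
cohomology $H$ of $[V/G]$ has a basis $h_g$ indexed by conjugacy classes, with
$h_g$ of degree $2\age(g)$ and with pairing $(h_g,h_{g^{-1}})=1/c(g)$. The
parameter space of the \emph{small} quantum cohomology is the subspace
$\Hs\subset H$ spanned by the $h_g$ with $\age(g)\le1$.

The genus zero invariants are the Hurwitz-Hodge integrals
\begin{equation}\label{eq:GW}
\langle h_{g_1}\psi^{k_1},\dots,h_{g_n}\psi^{k_n}\rangle
=\int_{\Mbar_{0,n}(g_1,\dots,g_n;BG)}
c(R^1\pi_*f^*V)\prod_i\psi_i^{k_i}.
\end{equation}
Here $\pi$ is the universal curve, $f$ is the universal map to $BG$, and the
fundamental class is normalized as in \cite{JK}. We collect them in the
operator
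\begin{equation}\label{eq:S}
S(\tau,x)\alpha=\alpha+\sum_{n\ge1,\,k\ge0}\ \sum_{[g]}
\frac{(-x)^{k+1}}{n!}\,
\langle\alpha,\underbrace{\tau,\dots,\tau}_{n},h_{g^{-1}}\psi^k\rangle\,
c(g)\,h_g,
\end{equation}
a power series in $\tau\in H$ with coefficients in $\End(H)[x]$. The series
\[
J(\tau,x)=S(\tau,x)h_1=\sum_{[g]}J_g(\tau,x)h_g=h_1-x\tau+O(x^2)
\]
is Givental's $J$-function, divided by $z$ and evaluated at $z=-1/x$. It
determines all genus zero invariants.

\subsection{Methods and results}\label{s:results}
On the Grothendieck group $K$ of $G$-equivariant coherent sheaves on $\P(V)$,
consider the Euler form and its symmetrization:
\[
\chi(E,F)=\sum_i(-1)^i\dim\Ext^i(E,F)^G,\qquad Q(E,F)=\chi(E,F)+\chi(F,E).
\]
Let $L$ be the quotient of $K$ by the radical of $Q$. The classes
$\delta_\rho=[\OO\otimes\rho]$, for $\rho\in\Irr G$, are pairwise orthogonal
and have square $2$. Given $u=(u_\rho)\in\C^{\Irr G}$ close to $0$, let $\V_u$
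be the local system on $\C^*\setminus\{e^{u_\rho}\}$ with fiber $L$, with
monodromy $\otimes\OO(-1)$ around $s=0$, and with the reflection in
$\delta_\rho$ as monodromy around $s=e^{u_\rho}$. These local systems form a
family $\V$.

\begin{Thm-nonumber}
The series $J(\tau,x)$ converges for $\tau$ near $0$ and all $x\in\C$. There
are a local biholomorphism $\tau\mapsto u$ from $(H,0)$ to $(\C^{\Irr G},0)$
and a holomorphic section $\Omega$ of $\V\otimes\OO$ such that
\[
\int_0^{e^{u_\rho}}Q(\Omega,\delta_\rho)\,s^x\frac{ds}{s}
=\sum_{[g]}\frac{\rho(g)}{c(g)}\,x^{N-\age(g)}J_g(\tau,x)
\prod_{j=1}^N\frac{\Gamma(x+\theta_j(g))}{\Gamma(x+\frac{j-1}N)}
\]
for all $\rho\in\Irr G$ and $\operatorname{Re}x>0$.
\end{Thm-nonumber}

This is contained in theorem \ref{thm:mirror}. Here $\rho(g)$ is the character
value, and the integral is regularized at its upper end. Both $\Omega$ and the
mirror map are characterized in terms of $\V$, with no reference to
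Gromov-Witten theory.

Call a variation of Hodge structure on $\V_u$ \emph{normalized} if it has
weight $0$, is polarized by $Q$, and makes each $\delta_\rho$ a class of type
$(0,0)$ in the limit $s\to e^{u_\rho}$. Our main result is theorem
\ref{thm:main}:

\begin{Thm-nonumber}
The local system $\V_0$ underlies a unique normalized variation of Hodge
structure. For $\tau$ near $0$, the local system $\V_{u(\tau)}$ underlies a
normalized variation with Hodge bundles of the same degrees if and only if
$\tau\in\Hs$. In that case the Hodge types $(p,-p)$ satisfy
$|p|\le\frac N2-1$, and $\Omega=(s\partial_s)^N\omega$ for a section $\omega$
of $F^{N/2-1}$.
\end{Thm-nonumber}

After a Tate twist, this is an effective variation of weight $N-2$, as one
expects from a pencil of $(N-2)$-folds with holomorphic form $\omega$ and
vanishing cycles $\delta_\rho$.

As there is no variety to supply the Hodge filtration, we obtain it from
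vector bundles on $\P^1$. Prescribing the order of vanishing at the points
$e^{u_\rho}$ gives a chain of extensions $\VV^p$ of the flat bundle. In
section \ref{s:hodge} we show that $F^p$ must be the ample part of $\VV^p$, and
that a variation deforms as soon as the degrees of these ample parts stay
constant. In section \ref{s:mirror} we produce the necessary global sections
from the invariants \eqref{eq:GW}. They exist along $\Hs$ because insertions
of age at most one bound the rank of the obstruction bundle.

Integrality and positivity together have a global consequence, proved in
theorem \ref{thm:global}. Let $C$ be the configuration space of points of
$\C^*$ that contains the configuration $\{e^{u_\rho(\tau)}\}$ for general
$\tau\in\Hs$.

\begin{Thm-nonumber}
There is a complex space $\KK$ with a finite holomorphic map to $C$, whose
points are polarized variations of Hodge structure obtained from $\V_u$ by
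isomonodromic deformation, and which contains the general small $\tau\in\Hs$
as an open subset.
\end{Thm-nonumber}

The small $J$-function continues meromorphically along the component of $\KK$
through these points (corollary \ref{cor:continuation}). That component is
thus a stringy K\"ahler moduli space for $\C^N/G$.

These results stop short of a geometric mirror. We do not prove that $\KK$ is
algebraic, nor that the variations come from a family of varieties. Both
statements are predicted by general conjectures of Simpson \cite{Si}.

\subsection{Relation to other work}
Bayer and Cadman \cite{BC} computed the integrand of \eqref{eq:GW} for cyclic
$G$ and derived linear recursions, which for $[\C^3/\mu_3]$ they identified
with the inversion of a mirror map. For abelian $G$, the hypergeometric mirror
formula is due to Coates, Corti, Iritani and Tseng \cite{CCIT}, the Hodge
theory of the mirror to Batyrev \cite{Ba}, and the comparison of integral
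structures to Iritani \cite{Ir1}. All of these rely on a splitting of $V$ into
characters.

For non-abelian $G$, Tseng's quantum Riemann-Roch theorem \cite{Ts} determines
the invariants as formal series. It is our main input from Gromov-Witten
theory. Descriptions beyond formal series have been found for special groups,
in connection with the crepant resolution conjecture: symmetric groups in
\cite{BG}, the tetrahedral group in \cite{BGh}, and binary dihedral groups in
\cite{Hu} and in the recent work of Brini and Ma \cite{BM}, which uses a
one-dimensional Landau-Ginzburg mirror.

The idea of building a mirror local system from reflections for a symmetrized
Euler form is due to Dubrovin \cite{Du} and Golyshev \cite{Go}; see also
\cite{CG}. At $u=0$ our local system is a sum of hypergeometric ones, whose
Hodge theory is known \cite{Ka,Fe}. The new point here is the deformation by
twisted sectors, which mixes these summands. Positivity statements of this
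kind were predicted by Cecotti and Vafa \cite{CV}, and proved near large
radius limits by Iritani \cite{Ir2}.

The space $\KK$ is a non-abelian Hodge locus in the sense of \cite{Si}; see
\cite{LL} for punctured curves. Our proof of its finiteness follows the
arguments of Deligne \cite{De} and Simpson. Engel and Tayou \cite{ET} prove
algebraicity of such loci under an anisotropy hypothesis on the monodromy,
which fails here when $N>2$. Proposition \ref{prop:ample} is a vanishing
theorem of Kodaira-Saito type, proved by means of the negativity of kernels of
Higgs fields \cite{Zu}.

\subsection{Notation and conventions}\label{s:notation}
We write $s=e^v$ for the coordinate on $\C^*$, and $D=s\partial_s=\partial_v$;
it acts on sections of flat bundles through the connection. We fix a positive
integer $m$ divisible by $N$ and by $|G|$. The letter $b$ always denotes an
element of $[0,1)\cap\frac1m\Z$. A form $Q$ polarizes a Hodge structure of
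weight $0$ if $Q(F^p,F^{1-p})=0$ and $(-1)^pQ(y,\bar y)>0$ for all nonzero $y$
of type $(p,-p)$.

We identify $H$ with $\C^{\Irr G}$ by
\begin{equation}\label{eq:fourier}
h_g\longmapsto\bigl(\rho(g)/c(g)\bigr)_\rho .
\end{equation}
If $H$ is viewed as the center of $\C G$, with $h_g$ the class sum, then the
operators of multiplication by elements of $H$ become exactly the diagonal
matrices. We write $U$ for the diagonal matrix with entries $u_\rho$. Finally,
$B$ is a polydisc around $0$ in $\C^{\Irr G}$, which is shrunk as needed.

\section{The mirror local system via the Euler form}\label{s:local}

In this section we construct $\V$ and describe its sections by their Mellin
transforms.

\subsection{A short guide to hypergeometric equations}\label{s:guide}
Let $\alpha_1,\dots,\alpha_r$ and $\beta_1,\dots,\beta_r$ be rational numbers
with $\alpha_i-\beta_j\notin\Z$ for all $i,j$. Assume that
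$a=\sum\beta_j-\sum\alpha_j-1$ lies in $\frac12+\Z$. We need the following
facts about the equation
\begin{equation}\label{eq:hyp}
\prod_j(D-\alpha_j)\,\Phi=s\prod_j(D+1-\beta_j)\,\Phi .
\end{equation}
\begin{enumerate}
\item Up to logarithms, the solutions behave like $s^{\alpha_j}$ at $0$ and
like $s^{\beta_j-1}$ at $\infty$. At $s=1$ there is a basis consisting of
$r-1$ holomorphic solutions and a solution $\xi=(1-s)^a\cdot(\text{unit})$.

\item (Levelt) The local system of solutions is irreducible. Up to
isomorphism, it is the only one of rank $r$ on $\C^*\setminus\{1\}$ whose
monodromy at $1$ is a reflection, and whose monodromies along a small and a
large counterclockwise circle have eigenvalues $e^{2\pi i\alpha_j}$ and
$e^{2\pi i\beta_j}$, respectively.

\item This local system underlies a polarized complex variation of Hodge
structure, unique up to a shift of the indices.

\item Up to a nonzero constant,
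$\int_0^1\xi(s)s^{x-1}ds=\prod_j\Gamma(x+\alpha_j)/\Gamma(x+\beta_j)$.
\end{enumerate}
For (1) and (2) see \cite{BH}. For (3) see \cite{Ka,Fe}, and \cite{De} for the
uniqueness. The integral in (4) is regularized as one half of the integral
along a loop from $0$ around $1$. The two sides of (4) satisfy the same first
order difference equation, and both are asymptotic to a nonzero multiple of
$x^{-a-1}$ as $x\to+\infty$; hence their ratio is constant.

\subsection{Construction of the local system}\label{s:construction}
Let $q=[\OO(-1)]$, so that $K=R(G)[q]/\det(q-V)$. Multiplication by $q$ is an
isometry of $L$, and $L$ is spanned by the classes $q^n\delta_\rho$. The
reflections $T_\rho(y)=y-Q(y,\delta_\rho)\delta_\rho$ commute; let $T$ be their
product.

Let $\V_0$ be the local system on $\C^*\setminus\{1\}$ with fiber $L$ along
$(0,1)$, counterclockwise monodromy $q$ around $0$, and monodromy $T$ around
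$1$. Assume $|u_\rho|<\frac12$ on $B$. On the complement of the divisors
$\{v=u_\rho\}$ in $B\times\{|v|<1\}$, there is a local system with fiber $L$
and monodromy $T_\rho$ around $\{v=u_\rho\}$. It agrees with the pull-back of
$\V_0$ for $\frac12<|v|<1$.

\begin{Def}
Let $\V$ be the local system on the complement of the divisors
$\{s=e^{u_\rho}\}$ in $B\times\C^*$ obtained by gluing these two, and let
$\V_u$ be its restriction to the fiber over $u$.
\end{Def}

Define $\varphi\colon K\to R(G)$ by
$\varphi(y)=\sum_\rho Q(y,\delta_\rho)\rho$. For a vector bundle $E$ we have
$\varphi(E)=[R\Gamma(E)]+[R\Gamma(E^\vee)^\vee]$, so $\varphi$ is
$R(G)$-linear. The radical of $Q$ consists of those $y$ with $\varphi(q^ny)=0$
for all $n$, and $T(y)=y-\varphi(y)[\OO]$. Therefore $R(G)$ acts on $\V_0$, and
\[
\V_0\otimes\C=\bigoplus_{[g]}\V^g,
\]
where $R(G)$ acts on $\V^g$ by evaluation at $g$. Let $\delta^g$ be the
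component of $[\OO]$ in $\V^g$. The orthogonality relations give
\begin{equation}\label{eq:deltas}
\delta_\rho=\sum_{[g]}\rho(g)\,\delta^g,\qquad
\overline{\delta^g}=\delta^{g^{-1}},\qquad
Q(\delta^g,\delta^{g^{-1}})=2/c(g).
\end{equation}
The form $Q$ pairs $\V^g$ perfectly with its conjugate $\V^{g^{-1}}$, and
trivially with the other summands.

\begin{Lem}\label{lem:levelt}
Remove the common elements from the multisets $\{\theta_j(g)\}$ and
$\{0,\frac1N,\dots,\frac{N-1}N\}$, and call the remainders $\{\alpha_j\}$ and
$\{\beta_j\}$. Then $\V^g$ is isomorphic to the local system of solutions of
\eqref{eq:hyp}.
\end{Lem}

\begin{proof}
As $N$ is even and $\det V$ is trivial, we have
$\varphi(q^n)=\Sym^nV-\Sym^{n-N}V$ for $n\ge1$. On $\V^g$, the operator $Tq$ is
a rank one perturbation of $q$. Hence
\[
\frac{\det(y-Tq)}{\det(y-q)}=1+\sum_{n\ge1}\varphi(q^n)(g)\,y^{-n}
=\frac{y^N-1}{\det(y-g\,|\,V)} .
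\]
The vector $\delta^g$ is cyclic for $q$, and $\varphi$ vanishes on no nonzero
$q$-stable subspace. So the denominator of the middle series, in lowest terms,
is $\det(y-q)$. The fraction on the left is therefore the reduced form of the
one on the right, and \ref{s:guide}(2) applies.
\end{proof}

\subsection{Reflection systems and their lattices}
We isolate the properties of $\V$ that matter for Hodge theory.

\begin{Def}\label{def:refl}
Let $Z$ be a complex manifold with finitely many holomorphic functions
$s_i=e^{u_i}\colon Z\to\C^*$, not necessarily distinct. A \emph{family of
reflection systems} over $Z$ is a real local system $\W$ on the complement of
their graphs in $Z\times\C^*$, with a flat nondegenerate symmetric form $Q$,
such that:
\begin{enumerate}
\item the $m$-th powers of the monodromies at $s=0$ and $s=\infty$ are
unipotent;
\item near each point of $Z\times\C^*$, it is the orthogonal sum of a constant
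system $\W'$ and of positive definite lines $\R\delta_i$, one for each graph
through the point, where $\delta_i$ has the monodromy of $(u_i-v)^{1/2}$;
\item no fiber has a nonzero flat section on the covering $s=t^m$.
\end{enumerate}
\end{Def}

The local system $\V\otimes\R$ is such a family over $B$. Condition (1)
follows from lemma \ref{lem:levelt}, and (2) holds by construction. A flat
section as in (3) would be orthogonal to all $q^n\delta_\rho$, hence zero.

Let $\P^1$ be the line with coordinate $t$. For $p\in\Z$, extend the pull-back
of $\W\otimes\OO$ to a vector bundle $\VV^p$ on $Z\times\P^1$ as follows. Along
$t=0$ and $t=\infty$, take Deligne's canonical extension, whose sections are
those of at most logarithmic growth. Along the graphs, take
\begin{equation}\label{eq:lattice}
\VV^p=(\W'\otimes\OO)\oplus\bigoplus_i\OO\cdot(u_i-v)^{p-1/2}\,\delta_i .
\end{equation}
We say that sections of \eqref{eq:lattice} have \emph{order} at least $p$.
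Three properties are immediate:
\begin{itemize}
\item $\VV^{p+1}\subset\VV^p$;
\item $Q$ is a perfect pairing between $\VV^p$ and $\VV^{1-p}$;
\item $D$ and the vector fields on $Z$ map $\VV^p$ to $\VV^{p-1}$, and
$\VV^p(-\infty)$ to $\VV^{p-1}(-\infty)$.
\end{itemize}

For $u\in Z$, let $\Sigma^{b,p}(u)$ be the space of holomorphic sections
$\sigma$ on the punctured $s$-line, of order at least $p$, such that
$s^{-b}\sigma$ grows at most logarithmically at $0$ and tends to zero at
$\infty$. These are the global sections of a vector bundle on the compactified
$s$-line, which varies holomorphically with $u$. Decomposing under $\mu_m$
gives
\begin{equation}\label{eq:decomp}
H^0\bigl(\P^1,\VV^p_u(-\infty)\bigr)=\bigoplus_b s^{-b}\,\Sigma^{b,p}(u).
\end{equation}

\subsection{Sections and their Mellin transforms}\label{s:mellin}
We return to $\V$. For $\sigma\in\Sigma^{b,p}(u)$ and $\operatorname{Re}x>0$,
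define $M\sigma(x)\in\C^{\Irr G}=H$ by
\[
(M\sigma)_\rho=\int_{-\infty}^{u_\rho}Q(\sigma,\delta_\rho)\,e^{xv}\,dv .
\]
This means one half of the integral from $-\infty$ to $-\frac34$, around the
circle $|v|=\frac34$, and back. The contour is independent of $u$, and the
only singularity of the integrand inside the circle is $u_\rho$. We have
$M(D\sigma)=-xM\sigma$. The asymptotic expansion of $M\sigma$ for
$x\to+\infty$ is computed term by term from
\begin{equation}\label{eq:laplace}
(u_\rho-v)^{k-1/2}\longmapsto\Gamma(k+\tfrac12)\,e^{xu_\rho}x^{-k-1/2}.
\end{equation}

Let $\theta^b_j(g)$ and $c^b_j$ be the representatives in $[b,b+1)$ of
$\theta_j(g)$ and $\frac{j-1}N$ modulo $\Z$. Put
\[
\Gamma^b_g(x)=\prod_{j=1}^N\frac{\Gamma(x+\theta_j^b(g))}{\Gamma(x+c_j^b)},
\qquad
p^b(g)=\sum_jc_j^b-\sum_j\theta_j^b(g)-\frac12 .
\]
Then $p^b(g)$ is an integer. As $\sum_j(c^b_j-b)<\frac{N+1}2$, we have
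\begin{equation}\label{eq:orders}
p^b(g)\le\tfrac N2-1,\qquad p^0(g)=\tfrac N2-1-\age(g).
\end{equation}
Define the \emph{symbol} $f=\sum f_gh_g$ of $\sigma\in\Sigma^{b,p}(u)$ by
\[
M\sigma(x)=\sum_{[g]}f_g(x)\,\Gamma_g^b(x)\,h_g .
\]

\begin{Lem}\label{lem:zero}
The symbol identifies $\Sigma^{b,p}(0)$ with the space of $f\in H[x]$ such
that $\deg f_g\le p^b(g)-p$ for all $g$. If $p\le p^b(g)$ for all $g$, then
the spaces $\Sigma^{b,p}(u)$ form a vector bundle on $B$, compatible with base
change.
\end{Lem}

\begin{proof}
Apply lemma \ref{lem:levelt} with the $\alpha_j,\beta_j$ replaced by their
representatives in $[b,b+1)$. The isomorphism from $\V^g$ to the solutions is
of the form $Q(\omega^b_g,\cdot)$ for a section $\omega^b_g$ of
$\V^{g^{-1}}\otimes\OO$. By \ref{s:guide}(1), this section lies in
$\Sigma^{b,p^b(g)}(0)$. By \ref{s:guide}(4), \eqref{eq:fourier} and
\eqref{eq:deltas}, it can be scaled to have symbol $h_g$. So
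$\sum f_g(-D)\omega^b_g$ has symbol $f$. By \eqref{eq:laplace}, it has order at
least $p$ exactly when the degree bounds hold.

It remains to see that there are no other sections. The bundle defining
$\Sigma^{b,p}(0)$ is a direct sum over conjugacy classes. On the summand
containing $\omega_g^b$, say of rank $r$, the connection is logarithmic. Its
residues have traces $\sum\alpha_j$ at $0$, $\sum(1-\beta_j)$ at $\infty$, and
$p-\frac12$ at $1$. The summand thus has degree $p^b(g)-p+1-r$ and Euler
characteristic $p^b(g)-p+1$. For $p\ll0$ there is no $H^1$, so we have found
all sections; the same then follows for every $p$. Comparing $h^0$ with the
Euler characteristic shows that $H^1$ vanishes whenever $p\le p^b(g)$ for all
$g$, which gives the last claim.
\end{proof}

In the next lemma, $\Gamma^b_g$ stands for its Stirling expansion, which lies
in $x^{-p^b(g)-1/2}\,\C[[x^{-1}]]$.

\begin{Lem}\label{lem:taylor}
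\begin{enumerate}
\item Let $A$ be an Artinian quotient of $\OO_{B,0}$. The symbol identifies
the module $\Sigma^{b,p}(A)$ of sections over $A$ with the set of
$f\in H[x]\otimes A$ such that
\[
e^{-xU}\sum_{[g]}f_g\Gamma_g^bh_g\ \in\ x^{-p-1/2}\,H[[x^{-1}]]\otimes A .
\]
\item The symbol of a holomorphic family $\sigma(u)\in\Sigma^{b,p}(u)$,
$u\in B$, is holomorphic on $B\times\C$. The symbol of any element of
$\Sigma^{b,p}(u)$ is entire.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Over $A$ the $u_\rho$ are nilpotent. So $(u_\rho-v)^{1/2}$ equals
$(-v)^{1/2}$ times a unit of $A[v^{-1}]$, and therefore
\[
\bigcup_p\Sigma^{b,p}(A)=\Bigl(\bigcup_p\Sigma^{b,p}(0)\Bigr)\otimes A
=H[x]\otimes A .
\]
The rule \eqref{eq:laplace} is compatible with Taylor expansion in $u_\rho$,
and $\Gamma(k+\frac12)\ne0$. It translates the condition on the order into the
stated one.

(2) Expanding $\sigma$ at $s=0$ continues $M\sigma$ meromorphically to
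$B\times\C$, with poles only along divisors $\{x=\text{const}\}$. The same
holds for the symbol. Its Taylor coefficients in $u$ are polynomials by (1),
so its polar parts vanish. Finally, any element of $\Sigma^{b,p}(u)$ extends
to a holomorphic family once $p$ is lowered sufficiently, by lemma
\ref{lem:zero}.
\end{proof}

\section{The mirror formula}\label{s:mirror}

\subsection{Quantum Riemann-Roch}
The definitions of section \ref{s:invariants} make sense for any
representation of a finite group, faithful or not, and the next proposition
holds in that generality. Let $\gamma(x)$ act on $h_g$ by
\[
\gamma_g(x)=\exp\Bigl(\sum_j\sum_{k\ge2}
\frac{(-1)^kB_k(\theta_j(g))}{k(k-1)}\,x^{1-k}\Bigr),
\]
where $B_k$ is the Bernoulli polynomial. Stirling's formula reads
\begin{equation}\label{eq:stirling}
\prod_j\Gamma(x+\theta_j(g))\sim
\bigl(\sqrt{2\pi}\,x^{x-1/2}e^{-x}\bigr)^N\,x^{\age(g)}\,\gamma_g(x).
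\end{equation}

\begin{Prop}[Tseng]\label{prop:qrr}
There is a unique formal map $\tau\mapsto u(\tau)$ with $u(0)=0$ such that
\[
e^{-xU(\tau)}\,\gamma(x)\,S(\tau,x)\in\End(H)[[x^{-1}]][[\tau]] .
\]
This map is invertible.
\end{Prop}

\begin{proof}
Put $z=1/x$. The theory \eqref{eq:GW} is that of $BG$, twisted by the inverse
total Chern class of $R\pi_*f^*V$. By \cite{Ts}, in the genus zero form of
\cite[section 4]{CCIT}, multiplication by $\gamma$ carries its Lagrangian cone
to the cone of $BG$.

The tangent spaces of the twisted cone are the spaces $S(\tau,x)H[[z]]$, with
coefficients completed in $\tau$; see \cite{Gi} and \cite[appendix B]{CCIT}.
For $BG$, the operator \eqref{eq:S} is multiplication by $e^{-x\tau}$ in the
center of $\C G$ \cite{JK}. So the tangent spaces of the cone of $BG$ are the
spaces $e^{xU}H[[z]]$. Since $\gamma$ takes tangent spaces to tangent spaces,
$u(\tau)$ exists.

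If $U$ and $U'$ both have the stated property, then $e^{x(U-U')}$ contains no
positive power of $x$, so $U=U'$. Finally, the terms linear in $\tau$ and $x$
show that to first order $-U$ is the twisted product with $\tau$. This sends
$h_1$ to $\tau$, so the map is invertible.
\end{proof}

\subsection{Convergence and the mirror formula}
Put $p_0=-\frac N2-1$. By lemmas \ref{lem:zero} and \ref{lem:taylor}, the
spaces $\Sigma^{0,p_0}(u)$ form a vector bundle, and truncation of the symbol
at $x=0$ is a holomorphic map
\begin{equation}\label{eq:jet}
\nu\colon\Sigma^{0,p_0}(u)\longrightarrow
\bigoplus_{[g]}\C[x]/(x^{N-\age(g)+1})\cdot h_g .
\end{equation}
By \eqref{eq:orders} it is an isomorphism at $u=0$, hence for all $u\in B$.
Define
\[
\Omega_k=\nu^{-1}\bigl(x^{N-\age(k)}h_k\bigr)\quad(k\in G),
\qquad\Omega=\Omega_1 .
\]
We write $S_{gk}$ for the coefficient of $h_g$ in $Sh_k$.

\begin{Thm}\label{thm:mirror}
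The map $u(\tau)$ converges near $0$. The series $S(\tau,x)$ converges for
$\tau$ near $0$ and all $x\in\C$. The symbol of $\Omega_k(u(\tau))$ is
\begin{equation}\label{eq:symbol}
\sum_{[g]}x^{N-\age(g)}\,S_{gk}(\tau,x)\,h_g .
\end{equation}
In particular, $-\tau_g$ is the coefficient of $x^{N-\age(g)+1}h_g$ in the
symbol of $\Omega$.
\end{Thm}

\begin{proof}
Let $f$ be the series \eqref{eq:symbol}, viewed as a power series in $u$ with
coefficients in $H[x]$. By \eqref{eq:stirling},
\[
\sum_{[g]}f_g\Gamma^0_gh_g=x^{-p_0-1/2}\,\kappa(x)\,\gamma(x)S(\tau,x)h_k,
\]
where the scalar $\kappa\in1+x^{-1}\C[[x^{-1}]]$ comes from the denominator of
$\Gamma_g^0$. By proposition \ref{prop:qrr} and lemma \ref{lem:taylor}(1), $f$
is the symbol of a formal section of the bundle $\Sigma^{0,p_0}$. As
$S=1+O(x)$, this formal section has the same image under $\nu$ as $\Omega_k$.
It is therefore the Taylor series of $\Omega_k$.

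By lemma \ref{lem:taylor}(2), $f$ converges on $B\times\C$. Taking $k=1$ and
using $J=h_1-x\tau+O(x^2)$, we see that $\tau$ is a holomorphic function of
$u$. It is locally invertible by proposition \ref{prop:qrr}.
\end{proof}

The case $k=1$ is the first theorem of the introduction.

\subsection{Insertions of age at most one}
For general $u$, the spaces $\Sigma^{b,p}(u)$ can be smaller than
$\Sigma^{b,p}(0)$. We now show that this does not happen along $\Hs$.

Let $(g,\zeta)\in G\times\mu_m$ act on $V$ by $\zeta^{-1}g$. The state space of
this larger group is a sum of copies $H_b$ of $H$, where $H_b$ is spanned by
the classes of the elements $(g,e^{2\pi ib})$. Such an element has exponents
$\theta_j^b(g)-b\in[0,1)$; let $\age^b(g)$ be their sum. Note that
\begin{equation}\label{eq:agediff}
\age^b(g)-\age^b(k)=p^b(k)-p^b(g).
\end{equation}
For $\tau\in H_0$, the operator \eqref{eq:S} of $G\times\mu_m$ preserves each
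$H_b$, because the monodromies in $\mu_m$ must have product $1$. Write
$S^b(\tau,x)$ and $\gamma^b(x)$ for the restrictions of $S$ and $\gamma$ to
$H_b\cong H$. Then $S^0=S$ and $\gamma^0=\gamma$.

\begin{Lem}\label{lem:twist}
\begin{enumerate}
\item For all $b$, the series $e^{-xU(\tau)}\gamma^b(x)S^b(\tau,x)$ lies in
$\End(H)[[x^{-1}]][[\tau]]$.
\item For $\tau\in\Hs$, the series $x^{\age^b(k)-\age^b(g)}S^b_{gk}(\tau,x)$
contains no negative power of $x$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Proposition \ref{prop:qrr} for $G\times\mu_m$ gives a multiplication
operator $\widetilde U(\tau)$. The character group of $\mu_m$ acts on
$\bigoplus H_b$ by ring automorphisms, which commute with $\gamma$ and with
$S(\tau,x)$ for $\tau\in H_0$. By uniqueness they commute with $\widetilde U$.
So $\widetilde U$ is multiplication by an element of $H_0$, and acts by the
same diagonal matrix on every $H_b$. Uniqueness for $b=0$ shows that this
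matrix is $U(\tau)$.

(2) Put $\tilde g=(g,e^{2\pi ib})$. A term of $S^b_{gk}$ of degree $n\ge1$ in
$\tau$ and $l+1$ in $x$ is a sum of integrals of $c(R^1\pi_*f^*V)\psi^l$ over
moduli spaces of dimension $n-1$. It vanishes unless
$l+\rk R^1\pi_*f^*V\ge n-1$. The $n$ middle insertions have age at most one.
So Riemann-Roch gives
\[
\rk R^1\pi_*f^*V\le\age^b(k)+n+\age(\tilde g^{-1})-N+\rk\pi_*f^*V .
\]
Now $\rk\pi_*f^*V\le\dim V^{\tilde g}$ and
$\age(\tilde g^{-1})+\age^b(g)=N-\dim V^{\tilde g}$. The rank is thus at most
$n+\age^b(k)-\age^b(g)$, and a nonzero term has $l+1\ge\age^b(g)-\age^b(k)$.
\end{proof}

\begin{Prop}\label{prop:constant}
For $\tau$ near $0$, the following are equivalent:
\begin{enumerate}
\item $\tau\in\Hs$;
\item $\dim\Sigma^{b,p}(u(\tau))=\dim\Sigma^{b,p}(0)$ for all $b$ and $p$;
\item $\Sigma^{0,N/2-1}(u(\tau))\ne0$.
\end{enumerate}
If they hold, the space in \textup{(3)} is spanned by a section $\omega$ with
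$D^N\omega=\Omega$.
\end{Prop}

\begin{proof}
(1)$\Rightarrow$(2). Let $Z\subset B$ be the image of a neighborhood of $0$ in
$\Hs$. Fix $b$ and $k$, put $y=x+b$, and set
\[
f=\sum_{[g]}y^{\age^b(k)-\age^b(g)}\,S^b_{gk}(\tau,y)\,h_g,\qquad\tau\in\Hs .
\]
By lemma \ref{lem:twist}(2), this power series has coefficients in $H[x]$. Its
value at $\tau=0$ is $h_k$. By \eqref{eq:stirling} in the variable $y$ and by
\eqref{eq:agediff},
\[
e^{-xU}\sum_{[g]}f_g\Gamma^b_gh_g
=y^{-p^b(k)-1/2}\,\kappa^b(y)\,e^{bU}\cdot e^{-yU}\gamma^b(y)S^b(\tau,y)h_k
\]
with a scalar $\kappa^b\in\C[[y^{-1}]]$. Lemmas \ref{lem:twist}(1) and
\ref{lem:taylor}(1) show that $f$ is the symbol of a formal section along $Z$,
of order at least $p^b(k)$, which extends $\omega^b_k$. Applying powers of $D$
and lemma \ref{lem:zero}, we find that every element of $\Sigma^{b,p}(0)$
extends to a formal section of order at least $p$ along $Z$.

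Fix $p'\ll0$. For $p>p'$, the space $\Sigma^{b,p}(u)$ is the kernel at $u$ of a
holomorphic map of vector bundles on $Z$, namely the map that takes the terms
of order less than $p$ of an element of $\Sigma^{b,p'}(u)$. Its kernel at $0$
extends formally, so its rank is constant near $0$. This proves (2) for
$p'<p\le\frac N2$. For $p\le p'$ it follows from lemma \ref{lem:zero}, and for
$p\ge\frac N2$ all the spaces vanish by \eqref{eq:orders}.

(2)$\Rightarrow$(3). By \eqref{eq:orders}, $\Sigma^{0,N/2-1}(0)$ is the line
spanned by $\omega^0_1$.

(3)$\Rightarrow$(1). Let $\omega\neq0$ lie in $\Sigma^{0,N/2-1}(u)$, with
symbol $f$. Then $D^N\omega$ lies in $\Sigma^{0,p_0}(u)$ and has symbol $x^Nf$.
Since $\age(g)\ge1$ for $g\ne1$, we get $\nu(D^N\omega)=f_1(0)\,\nu(\Omega)$,
and so $D^N\omega=f_1(0)\,\Omega$. By condition (3) of definition
\ref{def:refl}, $D$ is injective on sections. Hence $f_1(0)\neq0$, and we may
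assume $D^N\omega=\Omega$. By theorem \ref{thm:mirror}, the function
$x^{-\age(g)}J_g(\tau,x)=f_g(x)$ is regular at $x=0$. For $g\neq1$ we have
$J_g=-x\tau_g+O(x^2)$, which forces $\tau_g=0$ when $\age(g)\ge2$.
\end{proof}

\section{Deforming the Hodge filtration}\label{s:hodge}

This section is independent of Gromov-Witten theory. Its goal is the criterion
of proposition \ref{prop:open}.

\subsection{Preparations}
Let $\W$ be a single reflection system, and let $F$ be a variation of Hodge
structure of weight $0$ on $\W$, polarized by $Q$. Near a singular point $s_i$,
put $w^2=u_i-v$. The pull-back of $\W$ to the $w$-disc is constant, and the
variation extends across $w=0$ as a polarized variation \cite{Sch}. It
satisfies $F(-w)=TF(w)$, where $T$ is the local monodromy. We call $F$
\emph{normalized} if, at each singular point, the $(-1)$-eigenspace of $T$ has
type $(0,0)$ for $F(0)$.

Assume that $F$ is normalized. By the nilpotent orbit theorem at $0$ and
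$\infty$, each $F^p$ extends to a subbundle $\EE^p\subset\VV^p$ on $\P^1$. These
are the \emph{Hodge bundles} referred to in the introduction. As $F^{1-p}$ is
the orthogonal complement of $F^p$, we have
\begin{equation}\label{eq:dual}
(\VV^p/\EE^p)^\vee\cong\EE^{1-p}.
\end{equation}
Near $s_i$, the sections of $\VV^1$ are the holomorphic sections on the
$w$-disc which are \emph{invariant}, meaning $\sigma(-w)=T\sigma(w)$.

\begin{Lem}\label{lem:local}
Near a singular point $s_i$, the following hold.
\begin{enumerate}
\item For $p\ge1$, any frame of $\EE^p$ is a frame of $F^p$ on the $w$-disc,
including at $w=0$.
\item For $p\le1$, we have $\VV^p=\VV^1+\EE^p$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By normalization, $T$ acts trivially on $F^1(0)$. So $F^p$ has a frame of
invariant sections. It suffices to show that any invariant holomorphic section
$\sigma$ of $F^p$ lies in $\VV^p$. This is clear for $p=1$. For $p\ge2$, the
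vector $\partial_w\sigma(0)$ lies in $F^1(0)$ and in the $(-1)$-eigenspace of
$T$, so it is zero. Thus $D\sigma=-\partial_w\sigma/2w$ is an invariant
holomorphic section of $F^{p-1}$. By induction $D\sigma\in\VV^{p-1}$, which
implies $\sigma\in\VV^p$.

(2) Let $T\delta=-\delta$. Then $\delta\in F^0(0)$, and $\delta$ extends to a
holomorphic section $\tilde\delta$ of $F^0$ with
$\tilde\delta(-w)=-T\tilde\delta(w)$. The section $\tilde\delta/w$ lies in
$\EE^0$. As $\delta$ varies, the sections $D^j(\tilde\delta/w)$ of $\EE^{-j}$
generate $\VV^{-j}/\VV^{1-j}$ for every $j\ge0$.
\end{proof}

\subsection{The Hodge bundle is the ample part of the lattice}

\begin{Prop}\label{prop:ample}
For a normalized variation, $\EE^p$ is the subbundle of $\VV^p$ generated by
$H^0(\VV^p(-\infty))\otimes\OO(\infty)$, and
\[
\deg\EE^p=h^0(\VV^p(-\infty)).
\]
In particular, a reflection system has at most one normalized variation.
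\end{Prop}

\begin{proof}
We claim that $H^0(\VV^p/\EE^p)=0$ for all $p$. Granting this, $\VV^p/\EE^p$ is
a sum of line bundles of negative degree. By \eqref{eq:dual}, $\EE^p$ is then a
sum of line bundles of positive degree, and the proposition follows.

Let $\xi$ be a nonzero global section of $\VV^p/\EE^p$. Let $r<p$ be the
largest integer such that its local lifts $\sigma\in\VV^p$ lie in $F^r$. Let
$\xi_j$ be the class of $D^j\sigma$ in $F^{r-j}/F^{r-j+1}$. It does not depend
on the lift, so it is a holomorphic section on the punctured $t$-line. We have
$\xi_{j+1}=\vartheta\xi_j$, where $\vartheta$ is the Higgs field contracted
with $D$. Let $\eta=\xi_j$ be the last nonzero one, and put $n=r-j$.

We first bound the Hodge norm of $\eta$. Near a singular point in $\C^*$, it is
represented by $D^j\sigma$, which lies in $\VV^{p-j}\subset\VV^{n+1}$. If
$n\ge0$, this is a section of $\VV^1$. If $n<0$, then by lemma
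\ref{lem:local}(2) it becomes a section of $\VV^1$ after subtracting a section
of $\EE^{n+1}$, which does not change $\eta$. In either case $\|\eta\|$ is
bounded near that point. At $0$ and $\infty$, the representative lies in the
canonical extension. By Schmid's norm estimates \cite{Sch}, $\|\eta\|$ is
bounded there by a power of $\bigl|\log|t|\bigr|$.

Let $\nabla'$ be the $(1,0)$-part of the Chern connection, contracted with $D$.
Since $\vartheta\eta=0$, Griffiths' curvature formula gives
\[
\partial_v\partial_{\bar v}\|\eta\|^2
=\|\nabla'\eta\|^2+\|\vartheta^*\eta\|^2 .
\]
By Cauchy-Schwarz, $\log\|\eta\|$ is subharmonic. By the bounds above it
extends to a subharmonic function on $\P^1$, so it is constant. Then
$\nabla'\eta=\vartheta^*\eta=0$. This says that the lift of $\eta$ to the Hodge
component of type $(n,-n)$ is flat, contradicting condition (3) of definition
\ref{def:refl}.
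\end{proof}

\subsection{The deformation criterion}

\begin{Prop}\label{prop:open}
Let $\W$ be a family of reflection systems over a complex manifold $Z$, and
let $o\in Z$. Assume that $\W_o$ underlies a normalized variation, and that
$h^0(\VV^p_u(-\infty))$ is independent of $u\in Z$ for every $p$. Then, over a
neighborhood of $o$, the local system $\W$ underlies a variation of Hodge
structure polarized by $Q$ which is normalized on every fiber.
\end{Prop}

\begin{proof}
Let $r_p$ be the rank of $F^p$ on $\W_o$, so that $r_p+r_{1-p}=\rk\W$. We only
need to treat the finitely many $p$ with $0<r_p<\rk\W$.

By Grauert's theorem, the spaces $H^0(\VV^p_u(-\infty))$ form a vector bundle
$\mathcal H^p$ on $Z$. Consider the evaluation map
\[
\mathcal H^p\boxtimes\OO(\infty)\longrightarrow\VV^p
\]
on $Z\times\P^1$. By proposition \ref{prop:ample} it has rank $r_p$ at every
point of $\{o\}\times\P^1$. After shrinking $Z$, it has rank at least $r_p$
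everywhere. On the other hand, the images for $p$ and $1-p$ are orthogonal,
because $Q$ pairs $H^0(\VV_u^p(-\infty))$ with $H^0(\VV_u^{1-p}(-\infty))$ into
$H^0(\OO(-2\infty))=0$. So the rank is exactly $r_p$, and the image is a
subbundle $\EE^p\subset\VV^p$.

Let $F^p$ be the restriction of $\EE^p$ to the complement of the singular
divisors. It is $\mu_m$-invariant, so it descends to the $s$-line. We have
$F^{p+1}\subset F^p$ and $F^{1-p}=(F^p)^\perp$. Griffiths transversality holds
in all directions, since $D$ and the vector fields on $Z$ map $\mathcal H^p$ to
$\mathcal H^{p-1}$.

It remains to prove that $F$ takes values in the period domain, which is open
in its compact dual. As $\P^1$ is compact, it suffices to do so near each point
of $\{o\}\times\P^1$. At a regular point this is clear, and at $t=0,\infty$ it
is lemma \ref{lem:orbit}.

Consider a singular point $(o,s_i)$, and let $p\ge1$. Write a frame of $\EE^p$
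in terms of \eqref{eq:lattice}. Its components along the vectors $\delta_j$
are multiples of $(u_j-v)^{p-1/2}$, so they tend to zero at $(o,s_i)$ on every
branch. By lemma \ref{lem:local}(1), its components in $\W'$ tend to a basis of
the limit $F^p(0)$ of the variation on $\W_o$. Thus $F^p$ tends to $F^p(0)$ for
$p\ge1$. Taking orthogonal complements gives the same for $p\le0$. As $F(0)$ is
a polarized Hodge structure, so is $F$ near $(o,s_i)$.

Finally, on each fiber the limit of $F^1$ at $s_i$ is orthogonal to $\delta_i$,
again by \eqref{eq:lattice}. So the real vector $\delta_i$ lies in the limit of
$F^0$, and has type $(0,0)$.
\end{proof}

\section{The mirror variation of Hodge structure}

\subsection{Main theorem}
Put $d_p=\sum_b\sum_{[g]}\max\bigl(0,\,p^b(g)-p+1\bigr)$. By
\eqref{eq:decomp} and lemma \ref{lem:zero}, this is $h^0(\VV^p_0(-\infty))$.

\begin{Thm}\label{thm:main}
Let $G\subset\SL(N,\C)$ be finite, with $N$ even. For $\tau\in H$ near $0$,
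the following are equivalent:
\begin{enumerate}
\item $\tau\in\Hs$;
\item $\V_{u(\tau)}$ underlies a normalized variation of Hodge structure with
$\deg\EE^p=d_p$ for all $p$.
\end{enumerate}
These variations are unique, and together they form a polarized variation of
$\Z$-Hodge structure in the variables $(\tau,s)$. They satisfy $F^{N/2}=0$.
There is a section $\omega$ of $F^{N/2-1}$ with $D^N\omega=\Omega$ and
\[
\int_0^{e^{u_\rho}}Q(\omega,\delta_\rho)\,s^x\frac{ds}s
=\sum_{[g]}\frac{\rho(g)}{c(g)}\,x^{-\age(g)}J_g(\tau,x)\,\Gamma^0_g(x).
\]
\end{Thm}

\begin{proof}
We start with $\tau=0$. By lemma \ref{lem:levelt} and \ref{s:guide}(3), each
$\V^g$ underlies a polarized complex variation of Hodge structure. The
reflection $T$ preserves the limit Hodge structure at $s=1$, so its eigenline
$\C\delta^g$ has a single Hodge type. Shift the indices to make this type
$(0,0)$. This fixes the variation uniquely. Hence complex conjugation carries
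the variation on $\V^g$ to the one on $\V^{g^{-1}}$, and the direct sum is a
real variation of weight $0$.

As $\V^g$ is irreducible, the flat Hermitian form $Q(y,\bar y')$ on it is a
real multiple of the polarization. The multiple is positive, because
$Q(\delta^g,\overline{\delta^g})>0$ by \eqref{eq:deltas}. Distinct summands are
orthogonal for this form. So $\V_0$ underlies a normalized variation.

By proposition \ref{prop:constant} and \eqref{eq:decomp}, the numbers
$h^0(\VV^p_u(-\infty))$ are equal to $d_p$ along $\Hs$. Propositions
\ref{prop:open} and \ref{prop:ample} now give the variation over $\Hs$, its
uniqueness, and its degrees. In particular (1) implies (2).

Conversely, assume (2). By proposition \ref{prop:ample} and \eqref{eq:decomp},
the sum $\sum_b\dim\Sigma^{b,N/2-1}(u)$ has the same value as at $0$. By
semicontinuity no term can exceed its value at $0$, so each term is unchanged.
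Thus $\Sigma^{0,N/2-1}(u)\ne0$, and proposition \ref{prop:constant} gives (1).

We have $F^{N/2}=0$ because $d_{N/2}=0$ by \eqref{eq:orders}. The section
$\omega$ of proposition \ref{prop:constant} lies in $F^{N/2-1}$ by proposition
\ref{prop:ample}. The formula for its periods follows from theorem
\ref{thm:mirror} and $M\Omega=x^NM\omega$.
\end{proof}

\subsection{Remarks on the theorem}
For $N=2$ we have $\Hs=H$ and $F^1=0$. The theorem then says that $Q$ is
positive definite on $L$, so that the vectors $q^n\delta_\rho$ generate a
finite root system. This is the positivity behind the classical McKay
correspondence. In higher dimensions $Q$ is indefinite, and the variation of
Hodge structure takes the place of definiteness.

At the other extreme, $\C^N/G$ is terminal when no element has age one. Then
$\Hs=\C h_1$, and the only deformation in theorem \ref{thm:main} is the
rescaling of $s$.

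For an example in between, let the Weyl group of $E_8$ act on two copies of its
reflection representation. The elements of age one are the reflections, which
form a single conjugacy class. Modulo rescaling, we obtain a one-parameter
family of variations of weight $14$, after a Tate twist, although the quotient
has no projective crepant resolution \cite{GK}.

\section{The global K\"ahler moduli space}

\subsection{Isomonodromic continuation}
Call $\rho$ and $\rho'$ equivalent if $u_\rho(\tau)=u_{\rho'}(\tau)$ for all
small $\tau\in\Hs$. Let $C$ be the space of configurations of distinct points
of $\C^*$, indexed by the equivalence classes. Let $B^\circ\subset B$ be the
connected set where $u_\rho=u_{\rho'}$ holds exactly for equivalent
$\rho,\rho'$. Let $Z^\circ\subset B^\circ$ be the set of its points of the form
$u(\tau)$ with $\tau\in\Hs$.

A local system can be transported along any path in $C$. Let
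$\widetilde C\to C$ be the connected covering space whose points are
configurations together with the isomorphism class of a pair $(\W,Q)$ obtained
in this way from $(\V_u\otimes\R,Q)$, $u\in B^\circ$. It contains $B^\circ$ as
an open subset.

Transport preserves the monodromy group, the conjugacy classes of the local
monodromies, and the monodromy group of the covering $s=t^m$. So locally on
$\widetilde C$ these pairs form a family of reflection systems. Each of them
preserves a lattice, and is generated as a local system by the
$(-1)$-eigenspaces at its singular points.

\begin{Def}
Let $\KK\subset\widetilde C$ be the set of points at which $\W$ underlies a
normalized variation of Hodge structure with $\deg\EE^p=d_p$ for all $p$.
\end{Def}

\subsection{Finiteness}

\begin{Thm}\label{thm:global}
The set $\KK$ is a closed analytic subset of $\widetilde C$, and
$\KK\cap B^\circ=Z^\circ$. The map $\KK\to C$ is proper and has finite fibers.
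\end{Thm}

\begin{proof}
The equality $\KK\cap B^\circ=Z^\circ$ is theorem \ref{thm:main}.

Let $Y\subset\widetilde C$ be the analytic set where
$h^0(\VV^p(-\infty))\ge d_p$ for all $p$. It contains $\KK$ by proposition
\ref{prop:ample}. Near a point $o\in\KK$, these inequalities are equalities on
$Y$ by semicontinuity. Apply proposition \ref{prop:open} on a resolution of
$Y$, at each point of the compact fiber over $o$. It shows that $Y=\KK$ near
$o$.

It remains to prove that a sequence $\W_n$ in $\KK$, whose configurations
converge in $C$, has a subsequence converging in $\KK$. We use a local
trivialization to identify the fundamental groups of the punctured lines with
one group $\Pi$. The hyperbolic metrics of these curves converge locally
uniformly. By the Schwarz lemma for horizontal maps \cite{Sch}, the period maps
are uniformly Lipschitz for these metrics. So each element of $\Pi$ moves the
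Hodge structure at the base point by a distance bounded independently of $n$.

In particular, each element of $\Pi$ has bounded trace. The traces are
integers, and finitely many of them determine the character \cite{Pr}. The
representations are semisimple \cite{Sch}, and a semisimple real
representation carries only finitely many invariant nondegenerate symmetric
forms up to isomorphism. We may therefore assume that $(\W_n,Q)$ is a fixed
representation $(\W,Q)$ of $\Pi$. The sequence then converges in
$\widetilde C$.

The automorphism group of $(\W,Q)$ acts faithfully on the product of the
$(-1)$-eigenspaces. These are positive definite, so the group is compact. It
follows that the Hodge structures at the base point remain in a compact set.
Indeed, otherwise $\Pi$ would fix a point at infinity of the symmetric space of
$O(Q)$, so its image would lie in a proper parabolic subgroup. By
semisimplicity it would lie in a Levi factor, whose centralizer is not compact.

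By the Arzel\`a-Ascoli theorem, a subsequence of the period maps converges to
the period map of a variation on the limit curve, polarized by $Q$. The Schwarz
lemma gives convergence on the $w$-discs around the singular points as well, so
the limit is normalized.

For $p\ge1$, the degree of $\EE^p$ is the integral over the punctured $t$-line
of the Chern form of the Hodge metric on $F^p$. This follows from lemma
\ref{lem:local}(1) at the singular points and from \cite{Pe} at $0$ and
$\infty$. By the Schwarz lemma, these forms are bounded by a constant times the
hyperbolic area forms, which are uniformly integrable near the punctures. Hence
the limit has $\deg\EE^p=d_p$ for $p\ge1$. The degrees for $p\le0$ are then
determined by \eqref{eq:dual}. So the limit lies in $\KK$.
\end{proof}

Let $\KK_0$ be the irreducible component of $\KK$ which contains $Z^\circ$ near
the origin.

\begin{Cor}\label{cor:continuation}
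The configurations $\{e^{u_\rho(\tau)}\}$, for general small $\tau\in\Hs$, lie
in a closed analytic subset of $C$ of dimension $\dim\Hs$. For
$\operatorname{Re}x>0$, the small $J$-function continues meromorphically to the
universal covering of the normalization of $\KK_0$.
\end{Cor}

\begin{proof}
The first claim follows from Remmert's proper mapping theorem, applied to
$\KK_0\to C$. For the second, the dimensions of the spaces $\Sigma^{b,N/2-1}$
are upper semicontinuous on $\KK_0$ and have constant sum, so each is constant.
Thus $\Sigma^{0,N/2-1}$ is a line bundle on the covering. The Mellin transforms
of its local sections, taken along the transported paths, are holomorphic for
$\operatorname{Re}x>0$, and so are their Laurent coefficients at $x=0$. If $f$
is the symbol of a local generator, then $x^{\age(g)}f_g(x)/f_1(0)$ is
independent of the generator. It equals $J_g$ on $Z^\circ$ by theorem
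\ref{thm:main}.
\end{proof}

\appendix

\section{Nilpotent orbits with parameters}

\subsection{Openness of the polarization at a cusp}
The following lemma is a special case of a result of Cattani and Kaplan
\cite{CK}. We include the proof, since uniformity in the parameter is
essential above. Let $\DD$ be a period domain, $\check\DD$ its compact dual,
and $\mathfrak g$ the Lie algebra of its complex automorphism group.

\begin{Lem}\label{lem:orbit}
Let $\NN\in\mathfrak g$ be real and nilpotent, let $(Z,o)$ be a pointed complex
manifold, and let $\Psi(u,t)$ be a holomorphic map from a neighborhood of
$(o,0)\in Z\times\C$ to $\check\DD$. Assume that
\[
\Phi(u,\zeta)=\exp(\zeta\NN)\,\Psi(u,e^{2\pi i\zeta})
\]
satisfies Griffiths transversality in $\zeta$, and that $\Phi(o,\zeta)\in\DD$
for $\operatorname{Im}\zeta\gg0$. Then there is a constant $y_0$ such that
$\Phi(u,\zeta)\in\DD$ for all $u$ near $o$ and $\operatorname{Im}\zeta>y_0$.
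\end{Lem}

\begin{proof}
Put $F_0=\Psi(o,0)$, and let $W$ be the weight filtration of $\NN$. By
\cite{Sch}, $(W,F_0)$ is a mixed Hodge structure polarized by $\NN$. Let
$\mathfrak g=\bigoplus\mathfrak g^{j,k}$ be Deligne's bigrading, so that
$\NN\in\mathfrak g^{-1,-1}$. Near $(o,0)$ we can write $\Psi=\exp(X)F_0$, with
$X(u,t)\in\bigoplus_{j<0}\mathfrak g^{j,k}$ holomorphic and $X(o,0)=0$.

Transversality at $t=0$ says that $\Ad(e^{-X(u,0)})\NN$ lies in
$\bigoplus_{j\ge-1}\mathfrak g^{j,k}$. It differs from $\NN$ by an element of
$\bigoplus_{j\le-2}\mathfrak g^{j,k}$, so it equals $\NN$. Thus $X(u,0)$
commutes with $\NN$, and therefore lies in $W_0\mathfrak g$.

Choose a real grading $Y\in\mathfrak g$ of $W$ with $[Y,\NN]=-2\NN$, and put
$e(y)=y^{Y/2}$. The filtration $e(y)\exp(iy\NN)F_0$ converges to a point of
$\DD$ as $y\to\infty$ \cite{Sch,CKS}. For $\zeta=\lambda+iy$ we have
\[
e(y)\exp(-\lambda\NN)\,\Phi(u,\zeta)
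=\exp\bigl(\Ad(e(y)e^{iy\NN})X(u,t)\bigr)\cdot e(y)\exp(iy\NN)F_0 .
\]
The contribution of $X(u,0)$ to the exponent is $\Ad(e(y))X(u,0)$. For $y\ge1$
it is bounded by a constant times $|X(u,0)|$. The contribution of
$X(u,t)-X(u,0)$ is $O(y^ne^{-2\pi y})$ for some $n$. So the right-hand side
lies in $\DD$ for $u$ near $o$ and $y$ large. Since $e(y)\exp(-\lambda\NN)$ is
real, the same holds for $\Phi(u,\zeta)$.
\end{proof}

\end{document}
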